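\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\tp}{{\mathsf t}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Twists with a given Selmer rank]{On the number of twists of a superelliptic curve with a given Selmer rank}
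\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ell$ be a prime. We prove an asymptotic formula for the number of $\ell$-th power twists of a curve $y^\ell=f(x)$ over $\Q$ whose Jacobian variety has a given $(1-\zeta_\ell)$-Selmer rank. The formula holds for every rank that occurs infinitely often, with no hypothesis on $\ell$ or on the Galois group of $f$.
\end{abstract}

\maketitle

\section{Introduction}

A theorem of Silverman \cite{Sil} bounds the number of rational points on the twists of a fixed curve of genus $>1$ in terms of their Mordell--Weil rank, and descent bounds this rank by the dimension of a Selmer group. One is thus led to count the twists whose Selmer group has a given dimension. For certain superelliptic curves, Chang \cite{Cha} found a lower bound for this number. In this paper we find its asymptotic behaviour for all superelliptic curves of prime exponent over $\Q$.

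\begin{definition}
Let $\ell$ be a prime, $\F:=\F_\ell$, $\zeta:=e^{2\pi i/\ell}$, $K:=\Q(\zeta)$ and $\lambda:=1-\zeta$. Let $f\in\Q[x]$ have distinct roots and degree $d\ge2$ prime to $\ell$. Let $C_D$ be the smooth projective model of $y^\ell=D^df(x/D)$, let $J_D$ be its Jacobian variety, and let $J:=J_1$. Write $\mathcal P_\ell(X)$ for the set of positive $\ell$-th power-free integers up to $X$, and put
\[
s(D):=\dim_\F\Sel^\lambda(J_D,K),\qquad \mathcal N_N(X):=\#\{D\in\mathcal P_\ell(X):s(D)=N\}.
\]
More generally, $J$ may be any abelian variety over $\Q$ with a Galois-equivariant action of $\Z[\zeta]$, and $J_D$ its twist by the class of $D$ in $H^1(\Q,\mu_\ell)$. For $\ell=2$ this allows every abelian variety over $\Q$.
\end{definition}

The main theorem of \cite{Cha} assumes that $\ell$ is regular and that $f$ is irreducible over $K$ of prime degree. It gives $\mathcal N_N(X)\gg X/(\log X)^{\ep}$ for each value $N$ of $s$, with some $\ep<1$ which depends on $N$. The true exponent does not depend on $N$, and it is found as follows.

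\begin{definition}\label{def:eps}
Let $L:=K(J[\lambda^2])$ and $G:=\Gal(L/\Q)$. Consider the $G$-modules
\[
V:=J[\lambda]\otimes\Z[\Gal(K/\Q)]\ \subset\ V_2:=J[\lambda^2]\otimes\Z[\Gal(K/\Q)],
\]
where $G$ acts diagonally and $\lambda$ acts on the first factor. For a submodule $T\subset V$ and $\sigma\in G$, put
\[
\tau_T(\sigma):=\dim(\lambda^{-1}T/T)^\sigma-\dim V^\sigma .
\]
Let $\cT$ be the convex cone of real functions on $G$ generated by the $\tau_T$. Call $\sigma$ \emph{rare} if some non-negative function in $\cT$ is positive at $\sigma$. Let $G_0$ be the set of the other elements, and $\cT_0$ the restriction of $\cT$ to $G_0$.

Some non-negative $t_1\in\cT$ is positive at all rare elements. Adding a large multiple of $t_1$ shows that every nonzero function in $\cT_0$ takes a negative value. Hence the minimum
\[
1-\ep:=\min_{t\in\cT_0}\frac1{|G|}\sum_{\sigma\in G_0}e^{-t(\sigma)}
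=\inf_{t\in\cT}\frac1{|G|}\sum_{\sigma\in G}e^{-t(\sigma)}
\]
is attained at a unique $t^*\in\cT_0$. We have $0\le\ep<1$, since $\tau_T(1)=0$. Let $r$ be the dimension of the smallest face of $\cT_0$ containing $t^*$.
\end{definition}

\medskip\noindent\textbf{Theorem \ref{main}.}
\emph{Suppose that $s(D)=N$ for infinitely many positive $\ell$-th power-free $D$. Then there are $c_N>0$ and an integer $j_N\ge0$ such that
\[
\mathcal N_N(X)\sim c_N\,\frac{X}{(\log X)^{\ep}}\,(\log\log X)^{j_N-r/2}.
\]
If $G$ has no rare elements, then $j_N=0$.}
\medskip

The integer $j_N$ is the largest number of primes with rare Frobenius, outside a fixed finite set, which exactly divide a $D$ with $s(D)=N$. We do not give $c_N$ in closed form, and we do not determine which $N$ occur. For the curves of \cite{Cha}, and whether or not $\ell$ is regular, one occurrence is enough.

\medskip\noindent\textbf{Corollary \ref{cor:cycle}.}
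\emph{Suppose that $\Gal(f/K)$ contains a $d$-cycle, as it does when $d$ is prime and $f$ is irreducible over $K$. Then Theorem \ref{main} applies to every value $N=s(D_0)$.}
\medskip

The twists counted here have $\rank J_D(\Q)\le N$ by \cite[Corollary 3.7, Proposition 3.8]{Sch}. In genus $>1$ they have $\#C_D(\Q)\ll_{f,\ell}7^N$ by \cite{Sil}.

Much has been proved since \cite{Cha}. Mazur and Rubin \cite{MR} gave lower bounds of the same shape for elliptic curves over number fields. For $\ell=2$, the distribution of Selmer ranks is known for the elliptic curves of Heath-Brown \cite{HB}, Kane \cite{Kan}, and Pan and Tian \cite{PT}. Smith \cite{Sm1,Sm2} found it for abelian varieties under hypotheses on the submodules and endomorphisms of $J[2]$ and on universal Selmer elements, and Bartel and Morgan \cite{BM} allow certain extra endomorphisms. Unlike ours, these distribution theorems give explicit constants. We obtain a positive density in the following generality.

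\medskip\noindent\textbf{Corollary \ref{cor:two}.}
\emph{Let $J/\Q$ be an abelian variety such that $J[2]$ is semisimple. Every $2$-Selmer rank which occurs for infinitely many positive square-free twists occurs for a set of them with positive natural density.}
\medskip

For odd $\ell$, twists of superelliptic curves by all elements of $K^*$ are studied by Yu \cite{Yu}, and, for cubic $f$ under the extended Riemann hypothesis, by Keliher and Park \cite{KP}, who build on \cite{KMR}. The twists by rational integers form a thin subfamily. For the case of cubic twists of elliptic curves see \cite{KS1}. The closest general result is due to Koymans and Smith \cite{KS2}, who show that Tamagawa ratios determine the order of magnitude of Selmer moments in families with a constant Galois module. This does not determine how often a given rank occurs. We show in Corollary \ref{cor:odd} that for odd $\ell$ and typical $f$ every rank has density zero, so the bound of \cite{Cha} cannot be raised to a positive proportion. For example, take the cubic twists $y^2=x^3-AD^2$, where neither $-A$ nor $3A$ is a square. For every value $N$ of $s$,
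\[
\mathcal N_N(X)\sim c_N\,X/\sqrt{\log\log X}.
\]

Here is the plan of the proof. Section \ref{sec:sel} expresses $s(D)$ through the corank of a quadratic form built from power residue symbols. This description, the Tamagawa ratios $\tau_T$, and the division of the integers into boxes are adapted from Smith \cite{Sm1,Sm2}. Section \ref{sec:key} contains the two new steps, neither of which computes Selmer moments. One shows that the corank of a random model of our form has a limit law, in which every value that can occur has positive probability. The other shows that a random change of variables makes the true form equidistributed in the model, although some of its entries cannot be controlled. Section \ref{sec:main} proves the theorem and Section \ref{sec:cor} the corollaries. The facts that we need about the symbols are proved in Section \ref{sec:rec}.

\subsection*{Notation}
From now on $C$ is a large constant which may change from line to line, and $\vt:=\log\log X$. The \emph{polar form} of a quadratic form $E$ is $E(v+v')-E(v)-E(v')$. Rank, corank, orthogonality and nondegeneracy refer to the polar form. A form is \emph{split} if it is a sum of hyperbolic planes. If $E$ has invertible polar matrix $M$, we put $E^{-1}(z):=E(M^{-1}z)$, a form on the dual space. To \emph{eliminate} $v$ from $E(v)+z(w)(v)+E_1(w)$, where $z$ is linear, is to pass to $E_1(w)-E^{-1}(z(w))$. This preserves the corank.

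We use Witt's extension theorem in every characteristic. We also use Warning's theorem \cite{War}: a non-empty subset of $\F^k$ defined by equations whose degrees add up to $b$ has at least $\ell^{k-b}$ elements.

\section{A description of the $\lambda$-Selmer group}\label{sec:sel}

\begin{definition}\label{def:colour}
Fix a finite set $S$ of places of $\Q$ containing $\ell$, $\infty$ and the primes of bad reduction of $J$. Take it so large that the $S$-integers of every subfield $F\subset L$ form a principal ideal domain. Let $F_S:=\prod_{v\mid S}F_v$. An $S$-unit which is an $\ell$-th power in $F_S$ is an $\ell$-th power in $F$, because its $\ell$-th root generates an unramified extension of $F(\zeta)$ split at $S$.

Let $\tilde L$ be the maximal abelian extension of $L$ of exponent $\ell$ unramified outside $S$. A \emph{colour} is a pair $c=(\tilde\sigma_c,e_c)$, where $\tilde\sigma_c$ runs over fixed representatives of the conjugacy classes of $\Gal(\tilde L/\Q)$ and $1\le e_c<\ell$. Let $\sigma_c\in G$ be the image of $\tilde\sigma_c$, and $F_c:=L^{\sigma_c}$. We call $(1,1)$ the \emph{trivial colour}.

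A prime $q\notin S$ dividing $D$ has colour $c$ if its Frobenius class contains $\tilde\sigma_c$ and $q^{e_c}\,\|\,D$. Let $n(D)=(n_c)_c$ count these primes by colour, and let $D_S$ be the $S$-part of $D$. For a class function $t$ on $G$ we write $t(n):=\sum n_ct(\sigma_c)$.

A \emph{marking} of $q$ is a prime of $\tilde L$ over $q$ with Frobenius $\tilde\sigma_c$. Let $a$ be the prime of $L$ below it. The primes of $L$ over $q$ are then identified with $G/\langle\sigma_c\rangle$. Let $\pi_a$ generate the prime below $a$ in the $S$-integers of $F_c$. By class field theory, $\tilde\sigma_c$ determines the class of $\pi_a$ in $F_{c,S}^*$ modulo $\ell$-th powers and $S$-units. We normalize $\pi_a$ so that its class in $F_{c,S}^*/F_{c,S}^{*\ell}$ depends only on $\tilde\sigma_c$, and is trivial if $\tilde\sigma_c=1$. This determines $\pi_a$ up to $\ell$-th powers. Put $\pi_{ga}:=g\pi_a$ for $g\in G$.
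\end{definition}

\begin{definition}
Let $a\ne b$ be primes of $L$ over marked primes, with stabilizers $G_a$ and $G_b$. If $G_a\cap G_b$ fixes $\zeta$, let $\zeta^{[a,b]}$ be the $\ell$-th power residue symbol of $\pi_a$ at the prime of $L^{G_a}$ below $b$. Otherwise put $[a,b]:=0$. Let $\{a,b\}:=[a,b]-[b,a]\in\F$.
\end{definition}

\begin{definition}
Let $V(-1):=\Hom(\mu_\ell,V)$ and $V^*:=\Hom(V,\F)$. The map $z\mapsto(\zeta\mapsto\zeta z-z)$ identifies $V_2/V$ with $V(-1)$, and $\lambda^{-1}T/V$ with $T(-1)$. On $W:=V(-1)\oplus V^*$ define the quadratic form $Q(x,y):=\langle x,y\rangle:=y(x(\zeta))$, with polar form $B$. The group $G$ multiplies $Q$ by the inverse of the cyclotomic character.

Write $W_c:=W^{\sigma_c}=\cX_c\oplus\cY_c$. Both summands have dimension $\dim V^{\sigma_c}$, since $V(-1)\cong V$. Let $\delta_c:\cX_c\to V/(\sigma_c-1)V$ be the connecting map $z\mapsto\sigma_cz-z$.

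List the marked primes $q_1,q_2,\dots$ of $D$ according to a fixed order of the colours. Let $q_i$ have colour $c_i$ and exponent $e_i$. Let $\Omega_i$ be the set of primes of $L$ over $q_i$, and $a_i\in\Omega_i$ the marked one. Let $P$ be the $\F$-space with basis $\Omega:=\bigcup\Omega_i$, and $P^0$ the subspace of elements of degree $0$. A $G$-linear map $w=(x,y):P\to W$ is the same as a tuple of vectors $w_i=(x_i,y_i)=w(a_i)\in W_{c_i}$. Put
\[
\cL:=\operatorname{span}\{\,w\mapsto Q(w(\alpha)):\alpha\in P^0\}.
\]
This space of quadratic forms contains $B(w(\alpha),w(\alpha'))$ for $\alpha,\alpha'\in P^0$, and it is spanned by the $Q(w(a-b))$. Through the markings, all these objects depend only on $n=n(D)$.
\end{definition}

\begin{proposition}\label{prop:form}
Fix $D_S$ and the class of $n$ modulo $\ell$. There are a space $W_0=\cX_0\oplus\cY_0$ and quadratic forms $\Psi_0,\Psi_c,\kappa_{cc'}$ with the following properties. On $\cW_n:=W_0\oplus\Hom_G(P,W)$ put
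\[
\Phi_n:=\Psi_0(w_0)+\sum_i\Psi_{c_i}(w_0,w_i)+\sum_{i<j}\kappa_{c_ic_j}(w_i,w_j).
\]
\begin{enumerate}
\item[(a)] For each marked $D$ with these data, $2s(D)+\dim\cY_0-\dim\cX_0$ is the corank of
\begin{equation}\label{eq:PhiD}
\Phi_D=\Phi_n+\sum_i\eta_i-\sum_{i<j}e_ie_j\sum_{(a,b)\in(\Omega_i\times\Omega_j)/G}[b,a]\,Q(w(a-b)).
\end{equation}
Here $\eta_i$ is a linear combination of the $Q(w(a-b))$ with $a,b\in\Omega_i$, which depends only on $c_i$ and the marked prime $q_i$.
\item[(b)] $\Phi_n$ does not involve the $w_i$ of trivial colour.
\item[(c)] $\kappa_{cc'}(w_i,w_j)$ is a combination of the forms $\langle x(a-b),y(b)\rangle$ with $a\in\Omega_i$, $b\in\Omega_j$. The difference $\kappa_{cc}(w_i,w_j)-\kappa_{cc}(w_j,w_i)$ is a combination of the corresponding $Q(w(a-b))$. So a permutation of indices of one colour changes $\Phi_n$ by an element of $\cL$.
\item[(d)] $\Psi_c(0,w_i)+e_cy_i(\delta_cx_i)$ is a combination of the $\langle x(a),y(b)\rangle$ with $a,b\in\Omega_i$.
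\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal J:=\operatorname{Res}_{K/\Q}J_D=J_D\otimes\Z[\Gal(K/\Q)]$. By Shapiro's lemma, the Selmer group consists of the $\phi\in H^1(\Q,V)$ which lie, at each place $v$, in the image $\mathcal H_v$ of $(\mathcal J/V)(\Q_v)$. For $v\notin S$ not dividing $D$, this is the unramified subgroup.

At $q=q_i$, the group $(\mathcal J/V)(\Q_q)$ is the sum of its $\ell$-primary torsion and an $\ell$-divisible group. Inertia acts on $\ell$-primary torsion through the whole of $\mu_\ell$, so the first summand is $\cX_{c_i}$. Comparing the Galois actions on $J$ and $J_D$ gives
\[
\mathcal H_q=\{\delta_{c_i}x+(D)\cup x: x\in\cX_{c_i}\}.
\]
Here $(\cdot)$ denotes a Kummer class, and an unramified class is identified with its value at Frobenius.

Let $\cX_0$ be the group of classes unramified outside $S$. They are inflated from $\tilde L$. Put $\phi_x:=\sum_ie_i\operatorname{cor}_{F_{c_i}/\Q}((\pi_{a_i})\cup x_i)$. By the double coset formula, the restriction of $\phi_x$ at $b=a_i$ is
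\[
e_i(\pi_b)\cup x(b)+\sum_{a\in(\Omega\smallsetminus b)/G_b}e_a\,x(a)(\zeta^{[a,b]}),
\]
where $e_a:=e_j$ for $a\in\Omega_j$. The sum is unramified. We have used that corestriction on unramified classes is the projection $V/(\sigma^k-1)V\to V/(\sigma-1)V$. It follows that each class unramified outside $S$ and the $q_i$ is uniquely of the form $\phi_0+\phi_x$ with $\phi_0\in\cX_0$.

We have $D=u\prod\mathrm N(\pi_{a_i})^{e_i}$ for an $S$-unit $u$. Our data determine $u$ modulo $\ell$-th powers, and also the $\mathcal H_v$ for $v\in S$. The last display applies to $(D)-(u)$, with $\mu_\ell$ in place of $V$ and $x$ constant. Let $\cY_0$ be the dual of $\bigoplus_{v\in S}H^1(\Q_v,V)/\mathcal H_v$. Then the Selmer group is the left kernel of the following bilinear form in $(\phi_0,x)$ and $(y_0,y)$:
\begin{multline}\label{eq:bil}
\Phi_D:=y_0(\phi_0+\phi_x)+\sum_ie_i\,y_i\big((\phi_0-(u)\cup x_i)(\tilde\sigma_{c_i})-\delta_{c_i}x_i\big)\\
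+\sum_{(a,b)\in\Omega^2/G,\ a\ne b}e_ae_b\,[a,b]\,\langle x(a-b),y(b)\rangle .
\end{multline}
As a quadratic form on $\cW_n$, it has the corank stated in (a).

The first line of \eqref{eq:bil} is a sum of terms in $w_0$ or in $(w_0,w_i)$. The latter depend only on $c_i$ and vanish for the trivial colour. In the second line, the terms $(a,b)$ and $(b,a)$ add up to
\[
e_ae_b\big(\{a,b\}\langle x(a-b),y(b)\rangle-[b,a]\,Q(w(a-b))\big).
\]
By Lemma \ref{lem:rec}, the first summand depends only on the colours and vanishes if one of them is trivial. It contributes to $\kappa$, or to $\Psi_{c_i}$ if $a,b\in\Omega_i$. Exchanging $a$ and $b$ changes it by a multiple of $Q(w(a-b))$.

There remain the orbits containing both $(a,b)$ and $(b,a)$. For odd $\ell$ such an orbit contributes half of the last display. For $\ell=2$ its whole contribution depends only on the colour and vanishes for the trivial one, again by Lemma \ref{lem:rec}. All the assertions follow.
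\end{proof}

For a submodule $T\subset V$ let $\cY_c^T:=(T^\perp)^{\sigma_c}$, and let $\cX_c^T$ be the left kernel of the pairing $y(\delta_cx)$ on $T(-1)^{\sigma_c}\times\cY_c^T$. The exact sequence $0\to V/T\to\lambda^{-1}T/T\to T(-1)\to0$ gives
\begin{equation}\label{eq:tau}
\dim\cX_c^T+\dim\cY_c^T=\dim V^{\sigma_c}+\tau_T(\sigma_c).
\end{equation}

\begin{lemma}\label{lem:tam}
For all $D$ and $T$ we have $s(D)\ge\tau_T(n(D))-C$.
\end{lemma}
\begin{proof}
The bilinear form \eqref{eq:bil} vanishes on $\bigoplus\cX_{c_i}^T\times\bigoplus\cY_{c_i}^T$. By \eqref{eq:tau}, its left kernel has dimension at least $\tau_T(n)-\dim\cY_0$.
\end{proof}

\section{Two Key Propositions}\label{sec:key}

Fix $N$ and $D_S$. Let $p(n)$ be the proportion of the forms in the coset $\Phi_n+\cL$ which have corank $2N+\dim\cY_0-\dim\cX_0$. By \eqref{eq:PhiD}, $p(n(D))>0$ whenever $s(D)=N$.

Let $\cC_0$ be the set of colours with $e_c=1$ and $\sigma_c\in G_0$. Let $\cF\subset\mathbb R_{\ge0}^{\cC_0}$ be a rational polyhedral cone on which every $\tau_T$ is $\le0$, and which contains a vector with positive coordinates.

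\begin{proposition}\label{key1}
There are generators $g_1,\dots,g_s\in4\ell\,\Z^{\cC_0}$ of $\cF$ with the following property. Let $n_0$ be an integer vector indexed by the colours, non-negative outside $\cC_0$. Then $p(n_0+2\sum t_ig_i)$ has a limit as $\min t_i\to\infty$, for integers $t_i$. The limit is positive if $n_0\ge0$, $n_0\ne0$ and $p(n_0)>0$.
\end{proposition}

\begin{definition}\label{def:box}
Call a prime \emph{small} if it is at most $e^{\vt^3}$. Cut $(e^{\vt^3},\infty)$ into intervals $(Y,Y(1+\log^{-2}X)]$. Such an interval, and each prime in it, is \emph{large} if $Y\ge e^{\vt^{10}}$. A \emph{box} is the set of marked $D$ which have a given marked small part, one prime of a given colour in each of some given intervals, and no other prime. Let $\mathfrak m$ be the product of its small primes outside $S$.

By the Landau--Page theorem there is an absolute $c_0>0$ such that at most one quadratic field with $\log|\mathrm{disc}|\le\vt^4$ has a real zero of its zeta function above $1-c_0\vt^{-4}$. If this field exists, let $d_X$ be the part of its discriminant prime to $S$. By Siegel's theorem, $d_X$ grows faster than any power of $\vt$.

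Fix a constant $C_1$. A box is \emph{regular} if $d_X\nmid\mathfrak m$ (when $d_X$ exists), its elements are at most $X$, and they have at most $C_1\vt$ prime factors, of which at least $\vt/C_1$ have the trivial colour and at most $\vt^{1/3}$ are not large.
\end{definition}

\begin{proposition}\label{key2}
In a regular box with colour vector $n$, the proportion of $D$ with $s(D)=N$ is $p(n)+o(1)$ as $X\to\infty$, uniformly in the box.
\end{proposition}

\subsection{The limit law}
Fix the class of $n$ modulo $\ell$. In this subsection $c,c'\in\cC_0$. Let $P_c:=\F[G/\langle\sigma_c\rangle]$, so that $W_c=\Hom_G(P_c,W)$. Let $\cL_{cc'}$ be the span of the bilinear forms $B(v(a),v'(b))$ on $W_c\times W_{c'}$. Let $\beta_c$ be the bilinear part of $\kappa_{cc}$ minus the polar form of $\Psi_c(0,\cdot)$. By Proposition \ref{prop:form}(c), $\beta_c-\beta_c^\tp\in\cL_{cc}$.

Put $W_c^+:=W_c\oplus\F$. Let $\cA_{cc'}$ be the space of bilinear forms on $W_c^+\times W_{c'}^+$ spanned by $\cL_{cc'}\oplus0$ and, if $c=c'$, by $\beta_c\oplus1$.

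A \emph{graded space} is a family $U=(U_c)$ of $\F$-spaces. Its dimension is a vector, and its subspaces and linear maps are always graded. Write $U\otimes W:=\bigoplus U_c\otimes W_c$, and likewise $U\otimes W^+$. Let $\cL(U)$ and $\cA(U)$ be the spaces of bilinear forms on these two spaces whose block entries lie in the $\cL_{cc'}$ and the $\cA_{cc'}$, respectively. Both are stable under transposition. An element of $\cA(U)$ is the direct sum of bilinear forms $H_c$ on the $U_c$ and of a form in $\sum H_c\otimes\beta_c+\cL(U)$.

\begin{lemma}\label{lem:gadget}
Each integer vector of $\cF$ has a positive multiple $g$ such that $\cA(\F^g)$ contains a nondegenerate form.
\end{lemma}

\begin{proof}
We use the theorem on non-commutative rank \cite{FR,IQS}. It concerns a space $\mathcal M$ of bilinear forms on $\F^k\times\F^k$ such that $\dim\cX'+\dim\cY'\le k$ whenever all of $\mathcal M$ vanishes on $\cX'\times\cY'$. It states that $\mathcal M\otimes\operatorname{Mat}_j(\bar\F)$ then contains a nondegenerate form for some $j$.

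Let $\dim U\in\cF$. An element of $\cA(U)$ is nondegenerate if its blocks on the $U_c$, on $(U\otimes\cX)\times(U\otimes\cY)$ and on $(U\otimes\cY)\times(U\otimes\cX)$ are. By Proposition \ref{prop:form}(c,d), the second block runs over the space $\mathcal M$ of all matrices whose entries are combinations of the $\langle x(a),y(b)\rangle$ and, if $c=c'$, of $y(\delta_cx)$. The third runs over $\mathcal M^\tp$.

Suppose that $\mathcal M$ vanishes on $\cX'\times\cY'$. As $\mathcal M$ is stable under $\prod\operatorname{End}U_c$ on both sides, we may enlarge these spaces to $\bigoplus U_c\otimes\cX'_c$ and $\bigoplus U_c\otimes\cY'_c$, with $c$ in the support of $U$. Let $T(-1)$ be the submodule generated by the $\cX'_c$. Then $\cY'_c\subset\cY_c^T$, and $y(\delta_cx)$ vanishes on $\cX'_c\times\cY'_c$. Hence $\dim\cX'_c+\dim\cY'_c\le\dim\cX_c^T+\dim\cY_c^T$. Since $\tau_T(\dim U)\le0$, formula \eqref{eq:tau} shows that the theorem applies.

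So, after multiplying $\dim U$ by an integer, each block is nondegenerate on a non-empty Zariski open subset of $\cA(U)\otimes\bar\F$. Take a common point, defined over $\F_{\ell^j}$ say, and embed $\F_{\ell^j}$ in $\operatorname{Mat}_j(\F)$.
\end{proof}

Choose generators $g_i\in4\ell\,\Z^{\cC_0}$ of $\cF$ such that, for each class of $n$ modulo $\ell$, there are nondegenerate forms $\Gamma_i\in\cA(\F^{g_i})$.

\begin{lemma}\label{lem:limit}
Fix a space $W_*$, a random quadratic form $\Psi$ on it, and spaces $\cL_{*c}$ of bilinear forms on $W_*\times W_c$. Let $\dim U=2\sum t_ig_i$, and let $h_c(v)=H_c(v,v)$ be a split form on $U_c$. On $W_*\oplus(U\otimes W)$ put
\[
\Phi(w,v):=\Psi(w)+\Theta_1(w,v)+\Big(\Theta_2+\sum H_c\otimes\beta_c\Big)(v,v),
\]
where $\Theta_1\in\bigoplus U_c^*\otimes\cL_{*c}$ and $\Theta_2\in\cL(U)$ are uniform, and $\Psi,\Theta_1,\Theta_2$ are independent. Then $\Pr(\operatorname{corank}\Phi=R)$ has a limit as $\min t_i\to\infty$. The limit is positive if $\Pr(\operatorname{corank}\Psi=R)>0$.
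\end{lemma}

\begin{proof}
Since $\beta_c-\beta_c^\tp\in\cL_{cc}$, the law of $\Phi$ depends on $H_c$ only through $h_c$. It is therefore invariant under the isometries of the $h_c$. Let $E$ be the form $\Phi|_{U\otimes W}\oplus\bigoplus h_c$ on $U\otimes W^+$. Call $U'\subset U$ \emph{good} if $E$ is nondegenerate on $U'\otimes W^+$ and each $h_c$ is split on $U'_c$.

In the \emph{free model} we take instead $E(v)=A(v,v)$, with $A\in\cA(U)$ uniform. There the $h_c$ are all split with probability at least $1/C$, and conditioning on this event gives our $E$ up to isomorphism of $U$. So isomorphism-invariant events of small probability in the free model have small probability in ours.

\emph{Step 1. Let $\mathbf m:=2m\sum g_i$. If $\min t_i\ge m$, there is a good subspace of codimension $\mathbf m$ with probability $1-O(e^{-m/C})$.}

We work in the free model. Write $U$ as the sum of a space of dimension $\sum(t_i+m)g_i$ and, for each $i$, of $t_i-m$ blocks of dimension $g_i$. Reveal $A$ on the first space, and then adjoin the blocks one at a time. Inside the revealed space we keep a good subspace $U'$, initially $0$. It has a complement $U''$ of dimension $\sum(2m+k_i)g_i$, where $k_i$ blocks of type $i$ remain.

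Let $U_1$ be the next block, of type $i$. Reveal $A$ on $U'\oplus U''\oplus U_1$, except for its block $Z$ on $U''\times U_1$. After $U'$ is eliminated, the form on $U''$ is known. The pairing of $U''$ with $U_1$ is $Z+Z_0$, with $Z_0$ known and $Z$ uniform. By repeated use of Warning's theorem, any subspace of $U''$ of dimension $Cg_i$ contains one of dimension $g_i$ on which both the form and $Z_0$ vanish. We thus find $(m+k_i)/C-1$ such subspaces whose sum is direct.

Except with probability $O(e^{-(m+k_i)/C})$, the restriction of $Z$ to one of them, say $U_2$, is $\Gamma_i$. Then the form on $U_2\oplus U_1$ vanishes on $U_2$ and pairs it perfectly with $U_1$. So $U'\oplus U_2\oplus U_1$ is good, and it replaces $U'$. The failure probabilities add up to $O(e^{-m/C})$.

\emph{Step 2. Random subspaces.}
A map $u:U\to\F^{\mathbf m}$ is onto with good kernel exactly when the bordered form
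\begin{equation}\label{eq:border}
E(v)+z(u(v)),\qquad v\in U\otimes W^+,\quad z\in(\F^{\mathbf m}\otimes W^+)^*,
\end{equation}
is nondegenerate and its summands extending the $h_c$ are split. Suppose that $U'$ is good of codimension $\mathbf m$. Eliminating $U'$ from \eqref{eq:border} leaves a form of bounded size which decides this condition. Its coefficients have degree at most $2$ in $u$. By Warning's theorem, a proportion $\gg_m1$ of all $u$ give the same form as a quotient map by $U'$.

Let $u_1,\dots,u_k$ be independent uniform maps, and let $\mathcal G_i$ be the event that $u_i$ is onto with good kernel. Given $\eta\in(0,1/2)$, we can now fix $m$ and then $k$ so that
\begin{equation}\label{eq:cover}
\Pr(\mathcal G_1\cup\dots\cup\mathcal G_k)\ge1-\eta\qquad\text{whenever }\min t_i\ge m.
\end{equation}
In particular $\Pr(\mathcal G_1)\ge1/2k$. The restriction of $E$ to a split subspace of codimension $\mathbf m$ is our model with parameters $t_i-m$. Hence $E$ is nondegenerate with probability at least $1/2k$, for all $t_i\ge0$.

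\emph{Step 3. Fix $\mathbf k$, and let $u:\F^{\mathbf k}\to U^*$ be uniform and independent of $E$. Conditionally on $E$ being nondegenerate, the law of the pull-back $u^*E^{-1}$ converges.}

Consider all nondegenerate $\Gamma\in\cA(\F^g)$ with $g\in\sum\Z_{\ge0}g_i$. Let $\cA^-_{cc'}\subset W_c^+\otimes W_{c'}^+$ be the span of the block entries of their inverses. Write $E(v)=A(v,v)$ with $A\in\cA(U)$, and put $M:=A+A^\tp$. Then $E^{-1}$ has matrix $M^{-1}AM^{-1}$. Up to sign this is a block of the inverse of $\left(\begin{smallmatrix}M&A\\0&M\end{smallmatrix}\right)$, so its entries lie in the $\cA^-_{cc'}$.

We show that $u^*E^{-1}$ becomes uniform among the quadratic forms given by matrices with such entries. A nonzero functional on this space turns $u^*E^{-1}$ into a quadratic form in $u$. Its polar matrix has a block $\xi(M^{-1})$, where $\xi$ is a nonzero functional on some $\cA^-_{cc'}$, applied entrywise. A quadratic form of rank $\rho$ has normalized Gauss sum at most $\ell^{-\rho/2}$ in modulus. So it is enough to prove that $\rank\xi(M^{-1})\to\infty$ in probability.

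Write $\xi=\sum_{\nu=1}^bp_\nu\otimes p'_\nu$, with functionals $p_\nu$ on $W_c^+$ and $p'_\nu$ on $W_{c'}^+$. Let $M_c:U_c\to U_c^*$ be the block of $M$ on $U_c$. Let $\theta(M)$ be the linear map
\[
(v_1,\dots,v_b,z)\longmapsto\Big((Mv_\nu-M_{c'}z\otimes p'_\nu)_\nu,\ M_c\sum_\nu p_\nu(v_\nu)\Big)
\]
on $(U\otimes W^+)^b\oplus U_{c'}$. The map $\theta$ is linear in $M$. It commutes with direct sums and with tensoring by scalar matrices. For invertible $M$,
\begin{equation}\label{eq:theta}
\rank\theta(M)=b\dim(U\otimes W^+)+\rank\xi(M^{-1}).
\end{equation}

Choose $\Gamma_0$ as above, of dimension $g_0$, with $\xi(\Gamma_0^{-1})\ne0$. Put $M^{(i)}:=\left(\begin{smallmatrix}0&\Gamma_i\\ \Gamma_i^\tp&0\end{smallmatrix}\right)$ for $0\le i\le s$. Write $\dim U=2\sum_{i\ge0}t'_ig_i$ with all $t'_i\ge0$ and $t'_0\to\infty$. In the free model, the law of $A$ is unchanged if we add $\bigoplus Z_i\otimes M^{(i)}$, with independent uniform $t'_i\times t'_i$ matrices $Z_i$. Let $\theta_i$ be a maximal invertible submatrix of $\theta(M^{(i)})$. Then $\theta(M)$ has a square submatrix
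\[
\theta'+\bigoplus(Z_i+Z_i^\tp)\otimes\theta_i,
\]
with $\theta'$ independent of the $Z_i$.

View a vector in its domain as a tuple of matrices with $t'_i$ rows and boundedly many columns. There are $O(\ell^{\sum\rho_it'_i})$ tuples with ranks $\rho_i$, and each lies in the kernel with probability at most $\ell^{-\sum\rho_i(t'_i-\rho_i)}$. So the kernel has bounded expected size. With probability $1-o(1)$ we therefore have
\[
\rank\theta(M)\ge\sum t'_i\rank\theta(M^{(i)})-t'_0/2\ge b\dim(U\otimes W^+)+t'_0/2 .
\]
By Step 2, the same holds in our model conditioned on nondegeneracy. Now \eqref{eq:theta} proves the claim.

\emph{Step 4. Conclusion.}
Condition on $\mathcal G_1$. By Witt's theorem we may assume that $\ker u_1=U'$, where $U=U'\perp U''$ is a fixed splitting. Then $E':=E|_{U'\otimes W^+}$ is our model with parameters $t_i-m$, conditioned on nondegeneracy.

The terms of $\Phi$ joining $U'$ to $W_*$ and $U''$, and the restrictions of $u_2,\dots,u_k$ to $U'$, are linear in a bounded list of independent uniform vectors of the spaces $U_c'^*$. This list is a uniform map $u:\F^{\mathbf k}\to U'^*$. The data not involving $U'$ are independent of $(E',u)$ and have a fixed law. Eliminating $U'$ from $\Phi$ and from \eqref{eq:border} shows that $\operatorname{corank}\Phi$ and the events $\mathcal G_2,\dots,\mathcal G_k$ are fixed functions of these data and of $u^*E'^{-1}$. By Step 3, their joint conditional law converges.

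By inclusion--exclusion and the symmetry of the $u_i$, both
\[
\Pr\big(\operatorname{corank}\Phi=R,\ \textstyle\bigcup\mathcal G_i\big)/\Pr(\mathcal G_1)
\quad\text{and}\quad\Pr\big(\bigcup\mathcal G_i\big)/\Pr(\mathcal G_1)\ge1
\]
converge. So does their quotient, which differs from $\Pr(\operatorname{corank}\Phi=R)$ by at most $\eta$, by \eqref{eq:cover}. As $\eta$ is arbitrary, the limit exists.

Finally, $E$ is nondegenerate with probability bounded below. In that case, eliminating $U\otimes W$ changes $\Psi$ by a form whose coefficients are quadratic forms in $\Theta_1$. By Warning's theorem they all vanish with probability bounded below. These events are independent of $\Psi$, which gives the last assertion.
\end{proof}

We now bring $\Phi_n+\cL$ into this shape. For each $c$ let $I_c$ be a non-empty set of consecutive indices of colour $c$, with $|I_c|\equiv0$ or $1\pmod{2\ell}$. Let $\bar n$ be obtained from $n$ by deleting $I_c$ in the first case, and by contracting it to one index in the second. Let $U_c\subset\F^{I_c}$ be a space of vectors of sum $0$ which does not contain $\mathbf 1=(1,\dots,1)$. Let $\bar\cW\subset\cW_n$ consist of the $w$ that are constant on each $I_c$. We restrict all forms to the vectors $\bar w+v\in\bar\cW\oplus(U\otimes W)$.

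\begin{lemma}\label{lem:block}
The maps $w(\alpha)$ with $\alpha\in P^0$ restrict exactly to the maps $\bar w(\alpha)+v(\alpha')$, with $\alpha\in P^0$ and $\alpha'\in\bigoplus U_c^*\otimes P_c$ arbitrary. Modulo the restriction of $\cL$,
\[
\Phi_n(\bar w+v)\equiv\Phi_{\bar n}(\bar w)+\sum_c\ \sum_{i<j\text{ in }I_c}\beta_c(v_i,v_j).
\]
\end{lemma}

\begin{proof}
The first assertion holds because each functional on $U_c$ extends to one on $\F^{I_c}$ which kills $\mathbf1$. For the second we sort the terms by their degree in $v$. The part of degree $0$ is $\Phi_{\bar n}(\bar w)$, since $\binom{|I_c|}2=0$ in $\F$.

The part of degree $1$ is $\sum_i\partial_i(\bar w,v_i)$, where $\partial_i$ is the derivative of $\Phi_n$ in $w_i$. Transposing $i,j\in I_c$ fixes $\bar w$ and changes $\Phi_n$ by an element of $\cL$. So $\partial_i-\partial_j$ is a combination of forms $B(\bar w(\alpha),\cdot\,(a))$ with $\alpha\in P^0$. As $\sum_{I_c}v_i=0$, this part is $\equiv0$.

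In degree $2$, each $\kappa(v_i,v_j)$ is bilinear up to multiples of $Q(v_j(b))\equiv0$. The bilinear terms between different sets $I_c$ cancel. Lastly, $\sum_{I_c}v_i=0$ shows that $\sum_i\Psi_c(0,v_i)$ is minus the sum of the polar form over the pairs $i<j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key1}]
Let $h(v):=\sum_{i<j}v_iv_j$. If $8\ell\mid b$, then $h$ vanishes on a subspace $\Lambda\subset\F^b$ which contains $\mathbf 1$ and is its own orthogonal complement for the dot product. For $\ell=2$, take a sum of extended Hamming codes. For odd $\ell$, take any maximal isotropic subspace through $\mathbf1$. It follows that $h$ is split on the hyperplane of sum $0$ in $\F^{b+1}$. We shall also use this fact twice:
\begin{itemize}
\item[$(*)$] Suppose that, for a form on $\cW'\oplus Z\oplus Z'$, the space $Z$ is orthogonal to $\cW'\oplus Z$ and perfectly paired with $Z'$. Then the form has the same corank as its restriction to $\cW'$.
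\end{itemize}

First suppose that $n_0\ge0$, $n_0\ne0$ and $p(n_0)>0$. We claim that $p(n_1)>0$ for $n_1:=n_0+2\sum g_i$. Let $I_c$ be the new indices, and choose $\Lambda_c\subset\F^{I_c}$ as above. Apply Lemma \ref{lem:block} with $U_c$ a complement to $\mathbf1$ in $\Lambda_c$. The last sum there is $\equiv0$, because $h$ vanishes on $U_c$. Hence some $\Phi\in\Phi_{n_1}+\cL$ restricts to $\Phi_0\oplus0$ on $\cW_{n_0}\oplus(\Lambda\otimes W)$, where $\Phi_0\in\Phi_{n_0}+\cL$ has the required corank.

The polar form of $\Phi$ pairs $z\in\Lambda\otimes W$ with $w\in(\F^I/\Lambda)\otimes W$. Since $\sum_{I_c}z_i=0$, this pairing is $-\sum_c\sum_{i\in I_c}\beta_c(z_i,w_i)$ up to a matrix with entries in the $\cL_{cc'}$. Fix an old prime $o\in\Omega$; one exists because $n_0\ne0$. The forms
\[
B\big(w(\alpha-(\deg\alpha)o),\,w(\alpha')\big),\qquad\alpha\in(\F^{I_c})^*\otimes P_c,\quad\alpha'\in(\F^{I_{c'}}/\Lambda_{c'})^*\otimes P_{c'},
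\]
lie in $\cL$ and vanish on $\cW_{n_0}\oplus(\Lambda\otimes W)$. By adding them we can change that matrix at will. The dot product pairs $\Lambda_c$ perfectly with $\F^{I_c}/\Lambda_c$. So, in suitable bases, the pairing can be made equal to the $W$-block of $\bigoplus\Gamma_i$. The claim follows from $(*)$.

It therefore suffices to treat a starting vector $n_1$ which is positive on $\cC_0$. Let $n=n_1+2\sum t_ig_i$. Apply Lemma \ref{lem:block} with $I_c$ made of the new indices and one old one, and with $U_c$ the whole hyperplane of sum $0$. Then $\cW_n=\cW_{n_1}\oplus(U\otimes W)$, and $h_c:=h|_{U_c}$ is split.

Let $\cL'\subset\cL$ be spanned by the forms $B(w(\alpha_1),w(\alpha_2))$ with $\alpha_1,\alpha_2\in P^0$. The map $\alpha\mapsto Q(w(\alpha))$ is a homomorphism of $P^0$ onto $\cL/\cL'$. So a uniform element of $\Phi_n+\cL$ has the law of
\[
\Phi_{n_1}(\bar w)+\sum(H_c\otimes\beta_c)(v,v)+Q(\bar w(\alpha)+v(\alpha'))+\Theta,
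\]
with $\alpha$, $\alpha'$ and $\Theta\in\cL'$ independent and uniform.

For each $c$, $\alpha'$ has at most $|G|$ components, which are uniform vectors in $U_c^*\cong U_c$. With probability $1-o(1)$ they are linearly independent, and the quadratic form that they define has a law tending to the uniform one. Fix a splitting $U=U^0\perp U^1$ into split spaces, with $\dim U^0=2|G|\sum g_i$. By Witt's theorem, an isometry moves these vectors to a tuple in $U_c^0$ which depends only on that quadratic form. Up to $o(1)$ we are now in the situation of Lemma \ref{lem:limit}, with $W_*=\cW_{n_1}\oplus(U^0\otimes W)$ and with $U^1$ in place of $U$. So the limit exists.

Suppose that $p(n_1)>0$. With positive limiting probability the quadratic forms just mentioned are all zero. In this case we place the components of $\alpha'$ in maximal totally singular subspaces $\Lambda_c\subset U_c^0$, so that $v(\alpha')$ vanishes on $\Lambda\otimes W$. As before, some values of $\alpha$ and $\Theta|_{W_*}$ give the required corank on $\cW_{n_1}$ and satisfy $(*)$ with $Z=\Lambda\otimes W$. So $\Psi$ has this corank with positive probability, and the limit is positive by Lemma \ref{lem:limit}.
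\end{proof}

\subsection{Equidistribution in a box}

\begin{proof}[Proof of Proposition \ref{key2}]
Let $\mu$ be the law of $\Phi_D-\Phi_n\in\cL$ for $D$ uniform in the box. For a functional $\xi$ on $\cL$, let $\hat\mu(\xi)$ be the mean of $\zeta^{\xi(\Phi_D-\Phi_n)}$. We identify $\xi$ with the quadratic form $\xi(\alpha):=\xi(Q(w(\alpha)))$ on $P^0$. It is determined by the values $\xi(a-b)$, so there are $e^{O(\vt^2)}$ functionals. Note that $\xi(a-b)=0$ unless $G_a\cap G_b$ fixes $\zeta$.

By \eqref{eq:PhiD} and Lemma \ref{lem:rec}, a pair $q_i\ne q_j$ contributes a constant times $\chi(\pi_{a_i})$ to $\zeta^{\xi(\Phi_D-\Phi_n)}$. Here $\chi$ is the product of the residue symbols at the primes $b\in\Omega_j/G_{a_i}$ of $F_{c_i}$, raised to the powers $-e_ie_j\xi(a_i-b)$. Let $\mathcal B$ be the set of $\xi$ with $\xi(a-b)=0$ whenever $a$ and $b$ lie over distinct primes, neither of them small. If $\xi\notin\mathcal B$, we fix all primes but two and apply Lemma \ref{lem:bilinear}. This gives
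\begin{equation}\label{eq:offB}
\sum_{\xi\notin\mathcal B}|\hat\mu(\xi)|^2=o(1).
\end{equation}

For $\xi\in\mathcal B$, let $j(\xi)$ be the number of large $q_i$ with $\xi(a-b)\ne0$ for some $a,b\in\Omega_i$. The primes vary independently. So $|\hat\mu(\xi)|$ is at most the product, over the large $q_i$, of the modulus of the mean of $\zeta^{\xi(\eta_i)}\chi_i(\pi_{a_i})$. Here $\chi_i$ is a character modulo $\mathfrak m$, and it determines the values $\xi(a_i-b)$ for $b\mid\mathfrak m$.

Fix the values of $\xi$ within $\Omega_i$, and sum the square of this modulus over the $e^{O(\vt^{1/3})}$ characters $\chi_i$. If these values are zero, the sum is $1+O(e^{-\vt})$ by Lemma \ref{lem:cheb}. The same lemma shows that $\pi_{a_i}$ is nearly uniform modulo $\mathfrak m$ and $\ell$-th powers. So in every case the sum is at most $4$, by Parseval's identity. There are $e^{O(\vt^{2/3})}$ choices for the values $\xi(a-b)$ that involve no large prime. Thus
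\begin{equation}\label{eq:onB}
\sum_{\xi\in\mathcal B,\ j(\xi)=j}|\hat\mu(\xi)|^2\le e^{O(\vt^{2/3})}\binom{\lfloor C_1\vt\rfloor}jC^j .
\end{equation}
Moreover $\xi$ has rank at least $j(\xi)-1$. Indeed, fix $b$ over a large prime. On the vectors $a-b$, with $a$ over the other large primes, the polar matrix is $(-\xi(a-a'))$, which is block diagonal.

Now choose $k\asymp\vt$ large primes of trivial colour, leaving out at least one. Call their marked primes $b_1,\dots,b_k\in\Omega$; these have trivial stabilizers. Given $\alpha_1,\dots,\alpha_k\in P$ of degree $1$, let $\gamma$ be the $G$-linear endomorphism of $P$ which sends $b_i$ to $\alpha_i$ and fixes the other orbits. The invertible $\gamma$ form a group. They make up a proportion at least $1/C$ of all $\gamma$, as this is true of invertible $k\times k$ matrices over the finite ring $\F[G]$.

The substitution $w\mapsto w\circ\gamma$ preserves $\cL$ and coranks. It fixes $\Phi_n$ by Proposition \ref{prop:form}(b). So it is enough to show that the average $\bar\mu$ of $\mu$ over this group tends to the uniform law in total variation. By \eqref{eq:offB} and the Cauchy--Schwarz inequality,
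\[
\sum_{\xi\ne0}|\hat{\bar\mu}(\xi)|^2\le o(1)+2\sum_{0\ne\xi\in\mathcal B}|\hat\mu(\xi)|^2\Pr\nolimits_\gamma(\xi\circ\gamma\in\mathcal B).
\]
At the cost of a constant factor we may take the $\alpha_i$ independent. If $\xi\circ\gamma\in\mathcal B$, then $\xi(\alpha_i-\alpha_{i'})=0$ for all $i,i'$.

Divide the indices into sets of size $h$. On one set, the probability of these equations tends to $\ell^{-\binom h2}$ as $\rank\xi\to\infty$, by the bound for Gauss sums. The total of \eqref{eq:onB} over $j$ is $e^{O(\vt)}$. So we can fix $h$, and then $j_0$, such that the $\xi$ with $j(\xi)>j_0$ contribute $o(1)$.

For the other $\xi$, the total of \eqref{eq:onB} is $e^{o(\vt)}$. A nonzero quadratic form vanishes with probability at most $3/4$, so disjoint pairs of indices give $\Pr_\gamma\ll(3/4)^{k/2}$. The whole sum is therefore $o(1)$, and Parseval's identity finishes the proof.
\end{proof}

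\section{The Twists With a Given Selmer Rank}\label{sec:main}

Write $n=(n',n'',n''')$. Here $n'$ is indexed by $\cC_0$, $n''$ by the other colours with $e_c=1$, and $n'''$ by the colours with $e_c>1$. Let $|\cdot|$ denote the sum of the coordinates. Let $\rho_c$ be the density of the primes with Frobenius conjugate to $\tilde\sigma_c$. For $c\in\cC_0$ put $\nu_c:=\rho_ce^{-t^*(\sigma_c)}$, so that $|\nu|=1-\ep$.

Fix $D_S$, and let $\mathcal N(n)$ count the $D\in\mathcal P_\ell(X)$ with this $S$-part and with $n(D)=n$. Put
\[
\Pi(n):=\frac X{\log X}\prod_{e_c=1}\frac{(\rho_c\vt)^{n_c}}{n_c!}
=\frac X{(\log X)^\ep}\,e^{t^*(n')}\operatorname{Po}(n')\prod_{e_c=1,\ c\notin\cC_0}\frac{(\rho_c\vt)^{n_c}}{n_c!},
\]
where $\operatorname{Po}$ is the product of the Poisson laws with means $\nu_c\vt$.

\begin{lemma}\label{lem:count}
Let $R\ge1$. If $|n|\le R\vt$, then $\mathcal N(n)\ll_RR^{-|n'''|}\Pi(n)$. If $n''$ and $n'''$ are fixed and $n'=\nu\vt+O(\sqrt\vt)$, then $\mathcal N(n)\sim b\,\Pi(n)$, with $b>0$ depending only on $D_S$ and $n'''$.
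\end{lemma}

\begin{proof}
Write $z^n:=\prod z_c^{n_c}$ and $\rho(z):=\sum_{e_c=1}\rho_cz_c$. The series $\sum z^{n(D)}D^{-s}$ is a product of complex powers of fixed Hecke $L$-functions and of an Euler product which converges absolutely for $\Re s>1/2$. The Selberg--Delange theorem \cite[II.5]{Ten} gives, uniformly for bounded $z$,
\[
\sum_n\mathcal N(n)z^n=X(\log X)^{\rho(z)-1}\big(H(z)+O(1/\log X)\big).
\]
Here $H$ is the entire function
\[
H(z)=\frac1{D_S\,\Gamma(\rho(z))}\prod_q\Big(1-\frac1q\Big)^{\rho(z)}\Big(1+\sum_cz_cq^{-e_c}\Big),
\]
where $c$ runs over the colours that $q$ can have (none if $q\in S$).

As in \cite[II.6]{Ten}, apply Cauchy's formula on the circles $|z_c|=n_c/(\rho_c\vt)$ for $e_c=1$ and $|z_c|=R$ for $e_c>1$. A variable whose radius is zero is simply set to $0$. Taking absolute values gives the upper bound. In the second case the radii for $n''$ tend to $0$, and the integrals for $n'$ concentrate at $z_c=\nu_c/\rho_c$. So $b$ is the coefficient of $z^{n'''}$ in $H$ at these values. The Euler product shows that it is positive.
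\end{proof}

\begin{theorem}\label{main}
Suppose that $s(D)=N$ for infinitely many positive $\ell$-th power-free $D$, and let $j_N$ be the maximum of $|n''(D)|$ over these $D$. Then $j_N$ is finite, and there is $c_N>0$ such that
\[
\mathcal N_N(X)\sim c_N\,X(\log X)^{-\ep}(\log\log X)^{j_N-r/2}.
\]
\end{theorem}

\begin{proof}
Let $t_1$ be as in \ref{def:eps}. By Lemma \ref{lem:tam}, $t_1(n(D))$ is bounded when $s(D)=N$. Hence $j_N$ is finite.

\emph{The cone.} The minimality of $t^*$ gives $t(\nu)\le0$ for all $t\in\cT_0$, and $t^*(\nu)=0$. Call $T$ \emph{tight} if $\tau_T|_{G_0}$ lies in the smallest face containing $t^*$. Then $t^*$ is a combination, with strictly positive coefficients, of all the tight $\tau_T$. So $\nu$ lies in their common kernel $\mathcal E\subset\mathbb R^{\cC_0}$, which has codimension $r$. Let
\[
\cF:=\{x\in\mathcal E: x\ge0,\ \tau_T(x)\le0\text{ for all }T\}.
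\]
Faces of polyhedral cones are exposed, so some vector of $\mathcal E$ makes every non-tight $\tau_T$ negative. Adding a small multiple of it to $\nu$ gives an interior point of $\cF$ in $\mathcal E$. Choose $g_i$ as in Proposition \ref{key1}. The lattice $2\sum\Z g_i$ has finite index in $\mathcal E\cap\Z^{\cC_0}$.

\emph{Reduction to one stratum.} A \emph{stratum} consists of the $D$ with given $D_S$, $n''$, $n'''$ and coset $n'+\mathcal E$. If it contains a $D$ with $s(D)=N$, then $|n''|\le j_N$, and $\tau_T(n')\le C(1+|n'''|)$ for all tight $T$, by Lemma \ref{lem:tam}. These integers $\tau_T(n')$ determine the coset. So the sum of $e^{t^*(n')}$ over the relevant cosets is at most $C^{1+|n'''|}$.

Take $R$ large. There are $O(X/\log X)$ integers $D\le X$ with more than $R\vt$ prime factors, and we discard them. Each coset has Poisson mass $O(\vt^{-r/2})$, since $r$ of the coordinates are determined by the others. By Lemma \ref{lem:count}, the contribution of a stratum, divided by $X(\log X)^{-\ep}\vt^{j_N-r/2}$, is
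\[
\ll R^{-|n'''|}e^{t^*(n')}\vt^{|n''|-j_N}.
\]
This gives dominated convergence. It remains to show that each stratum with $|n''|=j_N$ has a limiting contribution, and that one of these limits is positive.

\emph{Division into boxes.} Fix such a stratum, and a vector $n$ in it with $n'=\nu\vt+O(\sqrt\vt)$. Then $\mathcal N(n)\ge X(\log X)^{-\ep}\vt^{-O(1)}$. We claim that almost all of the $D$ counted by $\mathcal N(n)$ lie in regular boxes. The conditions involving $C_1$ hold for suitable $C_1$, since the trivial colour is in $\cC_0$. There are $O(X\vt/\log^2X)$ such $D$ which have two primes in one interval, or whose box reaches past $X$.

For the other two conditions, let $\omega$ be the multiplicative function equal to $e^{-t^*(\sigma_c)}$ on primes of colour $c\in\cC_0$, to $1/\vt$ on the other primes outside $S$, and to $1$ on all remaining prime powers. Our $D$ have $\omega(D)\ge\vt^{-O(1)}$. For non-negative multiplicative functions bounded on prime powers we have
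\[
\sum_{D\le X}\omega(D)\ll\frac X{\log X}\exp\Big(\sum_{q\le X}\frac{\omega(q)}q\Big)
\]
by \cite[III.3]{Ten}, and here the right side is $\ll X(\log X)^{-\ep}$. Double $\omega$ at the powers of the primes that are not large. This shows that at most $X(\log X)^{-\ep}\vt^{O(1)}2^{-\vt^{1/3}}$ of our $D$ have more than $\vt^{1/3}$ such primes. If $d_X\mid D$, then $\omega(D/d_X)\ge d_X^{-1/2}\vt^{-O(1)}$, so there are at most $X(\log X)^{-\ep}\vt^{O(1)}d_X^{-1/2}$ such $D$. The claim follows.

All these $D$ have the same number of markings. By Proposition \ref{key2}, the number of them with $s(D)=N$ is $(p(n)+o(1))\mathcal N(n)$.

\emph{The sum over $n'$.} Divide the coset into finitely many classes $n_0'+2\sum\Z g_i$. Restrict the measure $\vt^{r/2}\operatorname{Po}$ to one class, and write it in the variable $(n'-\nu\vt)/\sqrt\vt$. By Stirling's formula it converges to a nondegenerate Gaussian measure on $\mathcal E$, and its tails are uniformly small. By Lemma \ref{lem:count} we may therefore assume that $n'=\nu\vt+O(\sqrt\vt)$, and that $n'-n'_0$ is at distance at least $\vt^{1/4}$ from the boundary of $\cF$ in $\mathcal E$.

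If $n'-n'_0$ is outside $\cF$, then some $\tau_T(n)$ is large, and no $D$ has $s(D)=N$. If it is inside, then $n'=n'_0+2\sum t_ig_i$ with integers $t_i\to\infty$. To see this, subtract a large multiple of $2\sum g_i$, write the result as a non-negative real combination of the $2g_i$, and round down. The remainder is a bounded lattice vector. So $p(n)$ tends to the limit given by Proposition \ref{key1}.

The class thus has a limiting contribution. It is a positive constant times this limit times the Gaussian measure of the tangent cone of $\cF$ at $\nu$. The last factor is positive, since $\cF$ has interior points.

Finally, among the infinitely many $D$ with $s(D)=N$ there is one with $|n''(D)|=j_N$ and $n(D)\ne0$. For $n_0=n(D)$, the limit in Proposition \ref{key1} is positive.
\end{proof}

\section{The Exponents for Some Jacobian Varieties}\label{sec:cor}

For a superelliptic curve, $J[\lambda]\oplus\F$ is the permutation module on the roots of $f$; see \cite[Proposition 3.2]{Sch}.

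\begin{corollary}\label{cor:cycle}
If $\Gal(f/K)$ contains a $d$-cycle, then Theorem \ref{main} applies to every value $N=s(D_0)$.
\end{corollary}
\begin{proof}
Infinitely many primes $q$ split in $K$ and have a $d$-cycle as Frobenius. Such a Frobenius fixes no nonzero point of $J[\lambda]$, so $H^1(K_v,J[\lambda])=0$ for $v\mid q$. Infinitely many of these $q$ have the same class in $\prod\Q_v^*/\Q_v^{*\ell}$, where $v$ runs over $S$ and the primes dividing $D_0$. Multiplying $D_0$ by any $\ell$ of them changes no local condition. So the value $N$ is taken infinitely often.
\end{proof}

\begin{corollary}\label{cor:two}
Let $\ell=2$, and let $J/\Q$ be an abelian variety with $J[2]$ semisimple. Then $\mathcal N_N(X)$ is either bounded or asymptotic to $c_NX$ with $c_N>0$.
\end{corollary}
\begin{proof}
We have $\tau_T(\sigma)\le\dim(V/T)^\sigma+\dim T^\sigma-\dim V^\sigma=0$. So there are no rare elements, $t^*=0$, and $\{0\}$ is a face of $\cT_0$. Hence $\ep=r=j_N=0$.
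\end{proof}

\begin{corollary}\label{cor:odd}
Let $\ell$ be odd. Suppose that $J[\lambda]$ is irreducible and that the splitting field of $f$ meets $K$ only in $\Q$. For $(g,a)\in\Gal(f/\Q)\times\F^*$, let $m_i(g,a)$ be the number of cycles of $g$ whose length $k$ satisfies $a^{ik}=1$, less $1$ if $a^i=1$. Then $\cT$ is the real span of the functions $m_{i-1}-m_i$, and $\mathcal N_N(X)=o(X)$ for every $N$. If $\ell=3$ and $\operatorname{odd}(g)$ is the number of cycles of odd length, then
\[
\ep=\frac12-\frac12\,\inf_{z>0}\ \frac1{|\Gal(f/\Q)|}\sum_gz^{\operatorname{odd}(g)-1}.
\]
\end{corollary}
\begin{proof}
We have $V_2=\bigoplus J[\lambda^2](i)$, with $i$ modulo $\ell-1$. The summands $J[\lambda](i)$ of $V$ are irreducible and pairwise non-isomorphic, and their fixed spaces have dimension $m_i$. So each $T$ is the sum over some set of indices, and $\tau_T$ is the sum of $m_{i-1}-m_i$ over this set. The sum over all indices is zero, so $\cT$ is the stated linear space. It is nonzero, as one sees at $(1,-1)$. If there are rare elements then $\ep>0$. Otherwise $j_N=0$ and $r=\dim\cT>0$. For $\ell=3$, the function $m_0-m_1$ is $0$ at $(g,1)$ and $\operatorname{odd}(g)-1$ at $(g,-1)$.
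\end{proof}

For instance, take $\ell=3$ and $\Gal(f/K)=S_d$. Corollaries \ref{cor:cycle} and \ref{cor:odd} give, for every value $N$ of $s$,
\[
\mathcal N_N(X)\sim c_NX\cdot\begin{cases}
(\log\log X)^{-1/2}&\text{if }d=2,\\
(\log X)^{-0.02248\ldots}(\log\log X)^{-1/2}&\text{if }d=4,\\
(\log X)^{-31/240}(\log\log X)^{j_N}&\text{if }d=5.
\end{cases}
\]
For $d=4$ we have $\ep=\frac12-\frac1{48}\min_{z>0}(z^3+14z+9/z)$. The case $f=x^2+A$ is the cubic twist family of the introduction.

\section{The Power Residue Symbols}\label{sec:rec}

For $\ell=2$, the second part of the next lemma is a form of the fact that the spin of a prime under an involution is governed by congruence conditions; compare \cite{FIMR}.

\begin{lemma}\label{lem:rec}
The number $\{a,b\}$ depends only on the colours $c,c'$ of $a,b$ and on their positions in $G/\langle\sigma_c\rangle$ and $G/\langle\sigma_{c'}\rangle$. It vanishes if one of the colours is trivial. The same holds for $[a,b]$ if $\ell=2$ and some $g\in G$ exchanges $a$ and $b$.
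\end{lemma}

\begin{proof}
Let $F:=L^{G_a\cap G_b}$. We may assume that $\zeta\in F$. Outside $S$, the divisors of $\pi_a$ and $\pi_b$ in $F$ are the primes below $a$ and $b$, and these are distinct. The prime below $b$ has the same residue field in $F$ as in $L^{G_a}$, so both symbols may be computed in $F$. By the reciprocity law, $\{a,b\}$ is, up to sign, the sum of the Hilbert symbols of $\pi_a$ and $\pi_b$ at the places over $S$. The normalization in \ref{def:colour} gives the first assertion.

For the second, $g$ induces an involution of $F$, with fixed field $F_0$ say. Consider the binary form $\operatorname{Tr}_{F/F_0}(\pi_az^2)$ over $F_0$. Outside $S$ it is unimodular, except at the prime below $a$ and $b$. That prime splits in $F$, and there the form is diagonal with entries $\pi_a,\pi_b$. So its Hasse invariant there is $(-1)^{[a,b]}$. By the product formula, this equals the product of the Hasse invariants over $S$, which depends only on the class of $\pi_a$ in $F_S^*/F_S^{*2}$. If that class is trivial, comparison with $\operatorname{Tr}_{F/F_0}(z^2)$ shows that the product is $1$.
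\end{proof}

The method of the next proof goes back to Heilbronn; see \cite[Theorem 5.2]{Sm1} for a general version.

\begin{lemma}\label{lem:bilinear}
Let $q<q'$ run over the marked primes of given colours in two distinct intervals of a regular box. Let $\pi(q')\in F$ be the generator attached to the marking of $q'$. For each marked $q$, let $\chi_q$ be a character of $(\cO_F/q)^*$ of order $\ell$. If $|b_q|,|b'_{q'}|\le1$, then the mean of $b_qb'_{q'}\chi_q(\pi(q'))$ is $O(e^{-\vt^3/C})$.
\end{lemma}

\begin{proof}
Let the intervals start at $Y<Y'$, and put $m:=[F:\Q]$ and $k:=3m$. Multiplying by $\ell$-th powers of $S$-units, we may take the $\pi(q')$ integral with all conjugates $O(Y'^{1/m})$. The products of $k$ of them lie in a cube $\mathcal Q\subset\cO_F$ of side $\asymp Y'^3$, and each point is represented $O(1)$ times. If $q_1\ne q_2$, then $\chi_{q_1}\bar\chi_{q_2}$ sums to zero over every cube of side $q_1q_2$. So its sum over $\mathcal Q$ is $O(|\mathcal Q|/Y)$.

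Let $\Sigma$ be the sum in question. By the inequalities of H\"older and Cauchy--Schwarz, there are $|b''_q|=1$ such that
\[
|\Sigma|^k\ll Y^{k-1}|\mathcal Q|^{1/2}\Big(\sum_{z\in\mathcal Q}\Big|\sum_qb''_q\chi_q(z)\Big|^2\Big)^{1/2}\ll Y^{k-1/2}\,Y'^{\,k}.
\]
By the Chebotarev theorem for $\tilde L$ with its classical error term, there are $\gg YY'/\log^6X$ pairs. Since $Y\ge e^{\vt^3}$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:cheb}
In a regular box, let $\chi$ be a character of $(\cO_{F_c}/\mathfrak m)^*$ of order $\ell$. The mean of $\chi(\pi_a)$ over the marked primes of colour $c$ in a large interval is $O(e^{-\vt^3})$.
\end{lemma}

\begin{proof}
Put $F:=F_c$. By \ref{def:colour}, the $S$-units modulo $\ell$-th powers embed in $F_S^*/F_S^{*\ell}$. So this group has a character $\chi_S$ such that $\chi\chi_S$ is trivial on the $S$-units. Then $\chi\chi_S$ defines a Hecke character of order $\ell$, and $\chi_S(\pi_a)$ is constant. The class field $F_\chi$ is ramified at a prime dividing $\mathfrak m$, so it is not contained in $\tilde L$.

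The marked primes correspond to the primes of degree one of $F':=\tilde L^{\tilde\sigma_c}$ with Artin symbol $\tilde\sigma_c$. The extension $\tilde LF_\chi/F'$ has group $\langle\tilde\sigma_c\rangle\times\Z/\ell\Z$, and $\log|\mathrm{disc}\,\tilde LF_\chi|=O(\vt^{10/3})$. Since $\log Y\ge\vt^{10}$, the theorem of Lagarias and Odlyzko \cite{LO} counts the primes up to $Y$ with a given Artin symbol with error $O(Y^\beta+Ye^{-\sqrt{\log Y}/C})$. Here $\beta$ is the possible exceptional zero.

By Stark \cite[Lemma 8]{Sta}, a real zero $\beta\ge1-(4m!\log|\mathrm{disc}|)^{-1}$ for a field of degree $m$ is a zero for one of its quadratic subfields. Our field is unramified outside $S$ and $\mathfrak m$, and $d_X\nmid\mathfrak m$. Hence $\beta\le1-c_0\vt^{-4}$. The error is therefore $O(Ye^{-\vt^5/C})$, which is enough.
\end{proof}

\begin{thebibliography}{FIMR13}
\bibitem[BM26]{BM} A.~Bartel and A.~Morgan, \emph{On 2-Selmer distributions for abelian varieties with extra endomorphisms}, with an appendix by S.~Frengley, arXiv:2612.02246.
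\bibitem[Cha05]{Cha} S.~Chang, \emph{On the arithmetic of twists of superelliptic curves}, arXiv:math/0509401.
\bibitem[FR04]{FR} M.~Fortin and C.~Reutenauer, \emph{Commutative/noncommutative rank of linear matrices and subspaces of matrices of low rank}, S\'em.\ Lothar.\ Combin. \textbf{52} (2004).
\bibitem[FIMR13]{FIMR} J.~Friedlander, H.~Iwaniec, B.~Mazur and K.~Rubin, \emph{The spin of prime ideals}, Invent.\ Math. \textbf{193} (2013), 697--749.
\bibitem[HB94]{HB} D.~R.~Heath-Brown, \emph{The size of Selmer groups for the congruent number problem II}, Invent.\ Math. \textbf{118} (1994), 331--370.
\bibitem[IQS18]{IQS} G.~Ivanyos, Y.~Qiao and K.~V.~Subrahmanyam, \emph{Constructive non-commutative rank computation is in deterministic polynomial time}, Comput.\ Complexity \textbf{27} (2018), 561--593.
\bibitem[Kan13]{Kan} D.~Kane, \emph{On the ranks of the 2-Selmer groups of twists of a given elliptic curve}, Algebra Number Theory \textbf{7} (2013), 1253--1279.
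\bibitem[KP26]{KP} D.~Keliher and S.~W.~Park, \emph{Distribution of Selmer ranks in prime cyclic extensions}, arXiv:2607.01126.
\bibitem[KMR14]{KMR} Z.~Klagsbrun, B.~Mazur and K.~Rubin, \emph{A Markov model for Selmer ranks in families of twists}, Compos.\ Math. \textbf{150} (2014), 1077--1106.
\bibitem[KS24]{KS1} P.~Koymans and A.~Smith, \emph{Sums of rational cubes and the 3-Selmer group}, arXiv:2405.09311.
\bibitem[KS26]{KS2} P.~Koymans and A.~Smith, \emph{Tamagawa ratios and unbounded Selmer moments}, arXiv:2606.31649.
\bibitem[LO77]{LO} J.~Lagarias and A.~Odlyzko, \emph{Effective versions of the Chebotarev density theorem}, in Algebraic Number Fields, Academic Press, 1977, 409--464.
\bibitem[MR10]{MR} B.~Mazur and K.~Rubin, \emph{Ranks of twists of elliptic curves and Hilbert's tenth problem}, Invent.\ Math. \textbf{181} (2010), 541--575.
\bibitem[PT25]{PT} J.~Pan and Y.~Tian, \emph{On the distribution of 2-Selmer ranks of quadratic twists of elliptic curves over $\Q$}, arXiv:2503.21462.
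\bibitem[Sch98]{Sch} E.~Schaefer, \emph{Computing a Selmer group of a Jacobian using functions on the curve}, Math.\ Ann. \textbf{310} (1998), 447--471.
\bibitem[Sil93]{Sil} J.~Silverman, \emph{A uniform bound for rational points on twists of a given curve}, J.~London Math.\ Soc.\ (2) \textbf{47} (1993), 385--394.
\bibitem[Smi22a]{Sm1} A.~Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I}, arXiv:2207.05674.
\bibitem[Smi22b]{Sm2} A.~Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families II}, arXiv:2207.05143.
\bibitem[Sta74]{Sta} H.~Stark, \emph{Some effective cases of the Brauer--Siegel theorem}, Invent.\ Math. \textbf{23} (1974), 135--152.
\bibitem[Ten15]{Ten} G.~Tenenbaum, \emph{Introduction to Analytic and Probabilistic Number Theory}, 3rd ed., AMS, 2015.
\bibitem[War35]{War} E.~Warning, \emph{Bemerkung zur vorstehenden Arbeit von Herrn Chevalley}, Abh.\ Math.\ Sem.\ Univ.\ Hamburg \textbf{11} (1935), 76--83.
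\bibitem[Yu15]{Yu} M.~Yu, \emph{Selmer ranks of twists of hyperelliptic curves and superelliptic curves}, arXiv:1511.07511.
\end{thebibliography}

\end{document}
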